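\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\detp}{{\det}'}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmi}{Theorem}
\newtheorem*{cori}{Corollary}
\newtheorem*{defii}{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
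\numberwithin{equation}{section}

\title{Probabilistic Schubert Calculus in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\la=(\la^1,\ldots,\la^s)$ be any Schubert problem on the Grassmannian $G(k,k+m)$ that has a complex solution. The number of complex solutions of the stretched problem $N\la$ is a polynomial in $N$, say of degree $d$. We prove that for uniformly random real flags the expected number of real solutions is
$$
\Big(\frac{N}{2\pi}\Big)^{d/2}\,|\cM(\la)|\,(1+o(1)),
$$
where $|\cM(\la)|$ is the Riemannian volume of the space of tuples of real symmetric matrices with spectra $\la^1,\ldots,\la^s$ and scalar sum, taken up to conjugation. Thus every Schubert problem obeys a square root law, with a geometric constant. Under a stability assumption we show that the number of real solutions concentrates around its mean and that the solutions equidistribute on $\cM(\la)$. For fixed $k$ and $s$, this determines the typical number of real solutions of almost all Schubert problems.
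\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A basic exercise in Schubert calculus reads: \emph{``How many lines meet four $N$-planes in general position in $(2N+1)$-space?''} Over $\C$ the answer is $N+1$. More generally one asks: \emph{``How many $k$-planes satisfy given Schubert conditions with respect to $s$ general flags?''} The answer is then a Littlewood--Richardson coefficient.

The number of real solutions depends on the flags. Vakil \cite{Va} proved that all solutions can be real, and for special classes of problems signed counts give lower bounds \cite{FiKh}. B\"urgisser and Lerario \cite{BL} proposed to take the flags at random, which leads to the question:
\begin{equation}\label{eq:question}
\textrm{\emph{``How many solutions of a random Schubert problem are real?''}}
\end{equation}
They studied the case where all conditions have codimension one. For fixed $k$ they found the exponential growth rate of the expectation, which Lerario and Mathis \cite{LM} refined to an asymptotic formula. Higher codimension was left open in \cite{BL}. Breiding, B\"urgisser, Lerario and Mathis \cite{BBLM} later expressed the expectations for arbitrary conditions as products in a ring of zonoids. They point out that, apart from projective spaces and the hypersurface case, very little is known about these numbers.

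In this paper we give an asymptotic answer to \eqref{eq:question} for arbitrary Schubert conditions, including triple intersections.

\subsection{Expected number of real solutions}

A \emph{Schubert problem} on $G(k,k+m)$ is a tuple $\la=(\la^1,\ldots,\la^s)$ of partitions in the $k\times m$ rectangle with $\sum_i|\la^i|=km$. Its solutions are the points of $\Omega_{\la^1}(E^1_\bullet)\cap\cdots\cap\Omega_{\la^s}(E^s_\bullet)$, where
$$
\Omega_\mu(E_\bullet):=\{V\mid \dim(V\cap E_{m+r-\mu_r})\ge r \text{ for } r=1,\ldots,k\}.
$$
We write $c(\la)$ for the number of complex solutions for general flags, and $E(\la)$ for the expected number of real solutions for independent, uniformly distributed real flags.

Multiplying all parts by $N$ gives a problem $N\la$ on $G(k,k+Nm)$. If $c(\la)>0$, then $c(N\la)$ is a polynomial in $N$ \cite{DW}, whose degree we call $d$. Its leading coefficient is the volume of a symplectic quotient, by a principle that goes back to Heckman \cite{He} and Guillemin and Sternberg \cite{GS}. We consider a real form of this quotient.

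Let $\cO$ be the manifold of tuples $(A_1,\ldots,A_s)$ of real symmetric $k\times k$ matrices such that $A_i$ has the spectrum $\la^i$. Its tangent vectors are the tuples $([\Omega_i,A_i])_i$ with $\Omega_i$ skew-symmetric. Writing $\Omega_i$ in an eigenbasis of $A_i$, we give such a vector the squared length
\begin{equation}\label{eq:metric}
\sum_i\sum_{r<a}(\la^i_r-\la^i_a)\,(\Omega_i)_{ra}^2 .
\end{equation}

\begin{defii}
The \emph{real Horn space} of $\la$ is $\cM(\la):=\cZ/O(k)$, where
$$
\cZ:=\{(A_1,\ldots,A_s)\in\cO\mid A_1+\cdots+A_s=mI\}.
$$
We denote by $|\cM(\la)|$ its $d$-dimensional volume in the quotient metric.
\end{defii}

The space $\cM(\la)$ may be singular, and its volume is positive and finite. Our main result is the following (Theorem~\ref{thm:mean}).

\begin{thmi}
For every Schubert problem $\la$ with $c(\la)>0$ we have, as $N\to\infty$,
$$
E(N\la)=\Big(\frac{N}{2\pi}\Big)^{d/2}\,|\cM(\la)|\,(1+o(1)).
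$$
\end{thmi}

\begin{cori}
Every Schubert problem with $c(\la)>0$ satisfies a square root law: if $v$ is the leading coefficient of the polynomial $c(N\la)$, then
$$
\lim_{N\to\infty}\frac{E(N\la)}{\sqrt{c(N\la)}}=\frac{|\cM(\la)|}{\sqrt{(2\pi)^d\,v}}.
$$
\end{cori}

The exponent is exactly $\frac12$ for each $k$. For conditions of codimension one, the exponent is larger than $\frac12$ and only approaches it as $k\to\infty$; see \cite{BL}.

\subsection{Typical number of real solutions}

Let $V$ be a real solution of $N\la$. The $i$th flag cuts out a flag in $V$. Let $A_i(V)$ be the symmetric operator on $V$ that is diagonal, with entries $\la^i_1,\ldots,\la^i_k$, in an orthonormal basis adapted to this flag. We obtain a point $A(V)\in\cO/O(k)$.

We call $\la$ \emph{stable} if for some point of $\cZ$ only the scalar matrices commute with all $A_i$. The following is Theorem~\ref{thm:lln}.

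\begin{thmi}
If $\la$ is stable, then for every continuous function $\psi$ on $\cO/O(k)$
$$
\Big(\frac{2\pi}{N}\Big)^{d/2}\sum_{V}\psi(A(V))\ \longrightarrow\ \int_{\cM(\la)}\psi\qquad\text{in }L^1,
$$
where $V$ runs over the real solutions of $N\la$. In particular, the number of real solutions divided by $E(N\la)$ tends to one in probability.
\end{thmi}

The proofs also apply to sequences of problems that are not multiples of a fixed one. As a result, for fixed $k\ge2$ and $s\ge3$ and $m\to\infty$, almost all Schubert problems $\la$ on $G(k,k+m)$ with $c(\la)>0$ have $(1+o(1))(2\pi)^{-d/2}|\cM(\la)|$ real solutions with probability $1-o(1)$ (Corollary~\ref{cor:almost}).

\begin{example}[Lines meeting four random $N$-planes]
The opening question is $N\la$ for $k=m=2$ and $\la^1=\cdots=\la^4=(1,0)$. Four orthogonal projections onto lines in $\R^2$ add up to $2I$ exactly when the lines form two orthogonal pairs. For each of the three pairings, the lines can be taken at the angles $t,\,t+\frac\pi2,\,-t,\,-t+\frac\pi2$ with $0\le t\le\frac\pi4$. This curve has speed $2$ and is orthogonal to the orbits. Hence $\cM(\la)$ is a triangle with sides of length $\frac\pi2$. The problem is stable, so among the $N+1$ lines typically $(1+o(1))\,3\sqrt{\pi N/8}$ are real.
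\end{example}

\subsection{Link to random determinants}

As in \cite{BL}, the expectation is an average absolute determinant. Here the rows come in a bounded number of large blocks, one for each subspace in a configuration of subspaces of $\R^k$. Since $E(N\la)$ grows only polynomially, we need this average up to a factor $1+o(1)$. We write it as an integral whose dimension does not depend on $N$ and apply Laplace's method. For configurations in $\cZ$, the normalized average turns out to be inversely proportional to the volume of the $O(k)$-orbit (Theorem~\ref{thm:det}). This produces the volume of the quotient $\cZ/O(k)$. An upper bound that holds uniformly on $\cZ$ (Theorem~\ref{thm:bound}) controls both the singularities of $\cM(\la)$ and pairs of nearby solutions.

Throughout, $k$ and $s$ are fixed. We do not treat problems in which $k$ grows, and we prove concentration only in the stable case.

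\subsection{Related work}

Square root laws begin with Kostlan \cite{Ko} and Shub and Smale \cite{SS} for polynomial systems, and with Edelman, Kostlan and Shub \cite{EKS} for eigenvalues. A random matrix pencil has about $\sqrt{\pi N/2}$ real eigenvalues \cite{EKS,FM}. This is the value of our formula for a circle of length $\pi$. Tarnowski \cite{Ta} argued that the density of real eigenvalues of a large random matrix is proportional to the square root of the density of complex ones. Our theorem can be read as a version of this principle in higher dimension. Concentration for large Kostlan systems was proved by Subag \cite{Su}, also with the second moment Kac--Rice formula.

Several of our tools are borrowed. Writing $|\det|$ as $\det^2/|\det|$, with anticommuting variables for the numerator, is a device from physics \cite{Fy}. Lemma~\ref{le:boson} is a special case of superbosonization \cite{LSZ}; see \cite{TZ} for its use with real Gaussian matrices. Mai and Speicher \cite{MS} related limiting determinants of Gaussian block matrices to capacity, which corresponds to our function $f$ below. Orbit volumes appear in a similar way in the work of Hall and Kirwin \cite{HK} on quantization and reduction.

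\section{Preliminaries}

We write $\|\cdot\|$ for the Frobenius norm and $\|\cdot\|_\op$ for the operator norm. Quadratic forms on Euclidean spaces are identified with symmetric operators, and $\detp$ is the product of the nonzero eigenvalues. The letters $c,C$ denote positive constants that do not depend on $N$, and $N$ is assumed to be large.

\subsection{Configurations of subspaces}

A \emph{configuration} in $\R^k$ is a finite family $F=(F_b)_{b\in B}$ of subspaces with weights $w_b>0$. We denote by $r_b$ the dimension of $F_b$ and by $P_b$ the orthogonal projection onto $F_b$, and we put
$$
P_b^\perp:=I-P_b,\qquad m:=\frac1k\sum_b w_br_b,\qquad |F-F'|^2:=\frac12\sum_b w_b\|P_b-P_b'\|^2 .
$$
For a $k\times k$ matrix $Y$, the tangent vector $Y\cdot F$ to the curve $e^{tY}F$ has the squared length
$$
\Delta(Y):=\sum_b w_b\|P_b^\perp YP_b\|^2 .
$$
If $S$ is positive definite, we write $S_b$ for its compression to $F_b$, and we define
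$$
\phi_F(S):=\sum_b w_b\log\det S_b-m\log\det S,\qquad f(F):=-\inf_S\phi_F(S)\in[0,\infty].
$$
For $g\in \mathrm{GL}_k(\R)$ and symmetric $H$ one checks directly that
\begin{align}
\phi_{gF}(S)&=\phi_F(g^TSg)-\phi_F(g^Tg),\label{eq:cocycle}\\
\phi_F(e^H)&=\tr\Big(\big(\textstyle\sum_b w_bP_b-mI\big)H\Big)+\tfrac12\Delta(H)+O(\|H\|^3).\label{eq:taylor}
\end{align}
The function $t\mapsto\phi_F(e^{tH})$ is convex, because $\det(e^{tH})_b$ is a nonnegative combination of exponentials by the Cauchy--Binet formula.

\subsection{Balanced configurations}

A configuration is \emph{balanced} if $\sum_bw_bP_b=mI$. We use the letter $z$ for balanced configurations. The \emph{commutant} $\cC$ of $z$ is the algebra of real matrices that commute with all $P_b$. It is closed under transposition. We put $O(\cC):=\cC\cap O(k)$ and $[H]:=\min\{\|H\|,\|H\|^2\}$.

\begin{lemma}\label{le:bal}
Let $z$ be balanced.
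\begin{enumerate}
\item The kernel of $\Delta$ is $\cC$, and $\Delta$ is the orthogonal sum of its restrictions $\Delta_+$ to the symmetric and $\Delta_-$ to the skew-symmetric matrices.
\item $\phi_z(S)\ge\Delta(S)/(2\|S\|_\op^2)$ for all positive definite $S$.
\item $\phi_z(e^H)\ge c\,[H]$ for all symmetric $H\perp\cC$, where $c>0$ depends on $z$ only through the smallest positive eigenvalue of $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Delta(Y)=m\|Y\|^2-\sum_bw_b\|P_bYP_b\|^2=\Delta(Y^T)$, which gives (1). For (2) we write
$$
\phi_z(S)=\sum_bw_b\big(\log\det S_b-\tr P_b\log S\big)=\sum_bw_b\int_0^\infty\Big(\tr P_b(S+t)^{-1}-\tr(S_b+t)^{-1}\Big)dt .
$$
By the Schur complement formula, the integrand is at least $\|P_b^\perp SP_b\|^2(\|S\|_\op+t)^{-3}$. Assertion (3) follows from \eqref{eq:taylor} and convexity.
\end{proof}

We denote the ranks of $\Delta_\pm$ by $a_\pm$. With groups measured in the Frobenius metric, the orbit of $z$ has the volume
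\begin{equation}\label{eq:orbit}
|O(k)z|=(\detp\Delta_-)^{1/2}\,|O(k)|\,/\,|O(\cC)| .
\end{equation}
The next lemma is a quantitative real form of a theorem of Kempf and Ness \cite{KN}. It is proved in \S\ref{app:KN}.

\begin{lemma}\label{le:KN}
If $f(F)<\infty$, there are $g_j\in\mathrm{GL}_k(\R)$ such that $\phi_F(g_j^Tg_j)\to-f(F)$ and $g_jF$ converges to a balanced configuration $F^*$ with $|F-F^*|^2\le f(F)$.
\end{lemma}

\subsection{The real Horn space}\label{se:horn}

The definitions of $\cO$, $\cZ$ and $\cM(\la)$ make sense for every \emph{shape} $\la$, by which we mean a tuple of real vectors $\la^i_1\ge\cdots\ge\la^i_k\ge\la^i_{k+1}:=0$, with $m:=\frac1k\sum_i|\la^i|>0$. Let $B$ be the set of pairs $b=(i,r)$ with $w_b:=\la^i_r-\la^i_{r+1}>0$. We identify a point of $\cO$ with the configuration in which $F_{(i,r)}$ is spanned by the first $r$ eigenvectors of $A_i$. Then $\cO$ is a product of partial flag manifolds, the distance $|F-F'|$ induces the metric \eqref{eq:metric}, and $\cZ$ is the set of balanced points. We put $D:=\dim\cO$.

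A shape is \emph{regular} if $\cZ\ne\emptyset$, the parts of each $\la^i$ are positive and distinct, and
\begin{equation}\label{eq:walls}
\sum_i\sum_{r\in I_i}\la^i_r\ne pm\qquad\text{whenever } \#I_1=\cdots=\#I_s=p,\quad 0<p<k .
\end{equation}
In this case $\cC=\R$ at all points of $\cZ$. Otherwise the $A_i$ would have a common invariant subspace of $\C^k$ of some dimension $0<p<k$, and taking traces would contradict \eqref{eq:walls}.

We study a sequence of Schubert problems $N\la_N$ in one of two situations:
\begin{enumerate}
\item[(I)] $\la_N=\la$ is a Schubert problem with $c(\la)>0$;
\item[(II)] $\la_N$ converges to a regular shape $\la$. Here $d:=D-k^2+1$.
\end{enumerate}
In (II) the manifold $\cO$ is fixed, while the weights, and hence $\cZ$ and $f$, vary with $N$. We suppress this dependence.

\begin{prop}\label{pro:horn}
There is a nonempty, open, $O(k)$-invariant set $\cZ^\circ\subseteq\cZ$ with the following properties.
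\begin{enumerate}
\item $\cZ^\circ$ is a submanifold of $\cO$ on which $\dim\cC$ is constant, and $\cZ^\circ/O(k)$ is a manifold of dimension $d$.
\item There is a semialgebraic set $\cS\subseteq\cZ$ that meets every orbit once, with $\dim\cS=d$ and $\dim(\cS\setminus\cZ^\circ)<d$.
\item The function $f$ is smooth near $\cZ^\circ$. The normal space of $\cZ^\circ$ at $z$ is an orthogonal sum $\{H\cdot z\mid H=H^T\}\oplus W'$, on which the quadratic part of $f$ is $(x,y)\mapsto2|x|^2+|y|^2$.
\item If $\la$ is stable, then $\cC=\R$ and $W'=0$ on $\cZ^\circ$. In \textup{(II)} we have $\cZ^\circ=\cZ$, and both $\cZ$ and the function $f$ near $\cZ$ depend smoothly on the weights.
\end{enumerate}
\end{prop}

This follows from standard invariant theory; see \S\ref{app:horn}. We note that
\begin{equation}\label{eq:dim}
D=d+a_++a_-+\dim W' .
\end{equation}
Integrals over $\cM(\la)$ are taken over $\cZ^\circ/O(k)$. The volume $|\cM(\la)|$ is at most the $d$-dimensional volume of $\cS$, which is finite.

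\subsection{Berezin integrals}

Let $\theta=(\theta^1,\theta^2)$ be a $j\times2k$ matrix, made of two $j\times k$ blocks, whose entries are the generators of an exterior algebra. The Berezin integral $\int d\theta$ takes the coefficient of top degree. We fix its sign by $\int d\theta\,e^{\langle\theta^1,q\theta^2\rangle}=\det q$ for operators $q$ on $\R^{j\times k}$.

We write $\C^{2k}=\R^k\otimes\C^2$ and let $k\times k$ matrices act on the first factor. Put $J:=I\otimes\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\tau(Q):=\frac12\tr(J^{-1}Q)$, so that $\tau(\theta^T\theta)=\langle\theta^1,\theta^2\rangle$. Pfaffians are normalized by $\Pf J=1$. Let
$$
\cQ:=\{uJu^T\mid u\in U(2k)\}
$$
be the manifold of skew-symmetric unitary matrices, with the metric $\frac12\|\cdot\|^2$. Let $\HH\subseteq\C^{2\times2}$ be the quaternions, and let $\cJ$ be the space of Hermitian elements of $\R^{k\times k}\otimes\HH$. Equivalently, $\cJ$ consists of the Hermitian $K$ for which $KJ$ is skew-symmetric. It is the sum of one copy of the symmetric and three copies of the skew-symmetric $k\times k$ matrices. For $Q\in\cQ$, every Hermitian matrix that is a polynomial in $QJ^{-1}$ lies in $\cJ$. In particular $\cQ=e^{i\cJ}J$.

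\begin{lemma}\label{le:boson}
There is a constant $c_{j,k}$ such that for all entire functions $p$ of a skew-symmetric $2k\times2k$ matrix and all $N>0$,
$$
\int d\theta\,p(\theta^T\theta)=c_{j,k}\,N^{-jk}\int_{\cQ}p(NQ)\,\Pf(Q)^{-j}\,dQ .
$$
\end{lemma}

\begin{proof}
Replacing $p(Q)$ by $p(uQu^T)$ multiplies the left-hand side by $(\det u)^j$. Hence we may replace $p$ by the Haar average $\bar p(Q):=\int_{U(2k)}p(uQu^T)(\det u)^{-j}du$. Since $\mathrm{GL}_{2k}(\C)$ has a dense orbit on the skew-symmetric matrices, we have $\bar p=N^{-jk}\bar p(NJ)\Pf^j$.
\end{proof}

\section{Integral geometry of Schubert problems}

\subsection{The average determinant of a configuration}\label{se:avdet}

Let $F$ be a configuration and let $\ell$ be a fixed integer. For use in \S\ref{se:lln} we allow one additional subspace $F_*\subseteq\R^k\otimes\R^\ell$, where matrices act on the first factor. We choose integers $n_b$ for $b\in B$ with $|n_b-Nw_b|\le\ell$, put $n_*:=1$, and assume that
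$$
\sum_bn_br_b=kM
$$
for an integer $M$. Sums and products that involve $n_b$ always include $b=*$. The \emph{standard case} is $n_b=Nw_b$, $F_*=0$, $M=Nm$.

Take independent standard Gaussian vectors $x_{b,1},\ldots,x_{b,n_b}\in\R^M$ for $b\in B$, and $x_{*,1}\in\R^M\otimes\R^\ell$. They define a random linear map between Euclidean spaces of dimension $kM$,
$$
X\colon\R^{M\times k}\to\bigoplus_bF_b^{\,n_b},\qquad T\mapsto(P_bT^Tx_{b,j})_{b,j}.
$$

\begin{defi}
The \emph{average determinant} of $F$ is $\cA(F):=\E|\det X|/\gamma_{k,M}$, where $\gamma_{k,M}:=\E|\det G|^k$ for a standard Gaussian $M\times M$ matrix $G$.
\end{defi}

The \emph{trivial configuration}, which consists of the single subspace $\R^k$ taken $M$ times, has $\cA=1$. By Gram--Schmidt orthogonalization,
\begin{equation}\label{eq:gamma}
\gamma_{k,M}=\prod_{j=1}^M(2\pi)^{k/2}\frac{|S^{j-1}|}{|S^{j+k-1}|}=\frac{(2\pi)^{kM/2}}{|G(k,k+M)|}.
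\end{equation}
The substitution $T\mapsto Tg$ shows that for $S=g^Tg$, with $g$ acting on $F_*$ as well,
\begin{equation}\label{eq:equiv}
\cA(gF)=\cA(F)\,(\det S)^{M/2}\prod_b(\det S_b)^{-n_b/2}.
\end{equation}
In the standard case the factor is $e^{-N\phi_F(S)/2}$. Since $\cA$ is continuous and bounded in $F$, Lemma~\ref{le:KN} then gives
\begin{equation}\label{eq:reduce}
\cA(F)=e^{-Nf(F)/2}\cA(F^*),
\end{equation}
with $\cA(F)=0$ if $f(F)=\infty$.

\subsection{Intersecting random Schubert varieties}\label{se:KR}

Consider the Schubert problem $N\la$ and put $M=Nm$. We realize the $i$th random flag by the orthogonal complements of the spans of the first few of a sequence of independent standard Gaussian vectors in $\R^{k+M}$. For $b=(i,r)\in B$, the Schubert condition says that the first $k-r+N\la^i_r$ of these vectors are orthogonal to an $r$-dimensional subspace $F_b\subseteq V$.

We give each vector the \emph{type} $b=(i,r)$ with the largest $r$ for which it occurs in this way, and we discard the vectors that do not occur. The remaining vectors, for all $i$, are denoted by $\xi_\beta$. We write $F_\beta,r_\beta$ for the subspace and the dimension belonging to the type of $\beta$. The number of vectors of type $b=(i,r)$ is
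$$
n_b^+=Nw_b+(r'-r),
$$
where $r'$ is the next larger index with $(i,r')\in B$, or $r'=k$ if there is none. We call the first $r'-r$ of them \emph{pivots}. Note that $\sum_b(n_b^+-Nw_b)r_b=D$.

The pairs $(V,F)$, where $F$ is a tuple of partial flags in $V$, form a bundle over $G(k,k+M)$ with fiber $\cO$. By Kleiman's transversality theorem, almost surely all solutions lie in the open Schubert cells. They then correspond bijectively to the zeros of the Gaussian section
$$
\sigma(V,F):=\big(\langle\xi_\beta,\cdot\rangle|_{F_\beta}\big)_\beta ,
$$
and $F$ represents the point $A(V)$. For a bounded, measurable, $O(k)$-invariant function $\psi$ on $\cO$ we put $Z(\psi):=\sum_V\psi(A(V))$.

\begin{prop}\label{pro:KR}
We have $\E Z(\psi)=\int_\cO\psi\rho_1\,dF$, where
$$
\rho_1(F)=(1+o(1))\Big(\frac N{2\pi}\Big)^{D/2}\cA(F).
$$
Here $\cA$ refers to the standard case, and the $o(1)$ does not depend on $F$.
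\end{prop}

\begin{proof}
The value $\sigma(V,F)$ is a standard Gaussian vector of dimension $kM+D$. The Kac--Rice formula \cite[Thm.~6.2]{AW}, orthogonal invariance and \eqref{eq:gamma} give
$$
\rho_1(F)=(2\pi)^{-D/2}\,\gamma_{k,M}^{-1}\,\E\big(|\det d\sigma|\ \big|\ \sigma=0\big)
$$
at $V=\R^k$. Write $\xi_\beta=(h_\beta,x_\beta)\in\R^k\oplus\R^M$. Under the condition, $h_\beta$ is standard Gaussian in $F_\beta^\perp$ and independent of $x_\beta$. The derivative $d\sigma$ sends a tangent vector $(T,\dot F)$ to the linear forms
\begin{equation}\label{eq:dsigma}
F_\beta\ni e\ \mapsto\ \langle x_\beta,Te\rangle+\langle h_\beta,\dot F_\beta e\rangle .
\end{equation}

We condition on the $h_\beta$ and simplify the rows belonging to one index $i$, which we drop from the notation. Let $e_1,\ldots,e_k$ be an orthonormal basis adapted to the flag, and put $U_r:=\mathrm{span}\{e_a\mid\la_a<\la_r\}$. All $h_\beta$ with $r_\beta\ge r$ lie in $U_r$, and those of the pivots almost surely form a basis. Let $H_r$ be the operator $\sum_{r_\beta\ge r}h_\beta h_\beta^T$ on $U_r$, and let $H_r^{\rm piv}$ be the same sum over the pivots.

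If $\beta$ is not a pivot, write $h_\beta=\sum_\alpha y_{\beta\alpha}h_\alpha$ with pivots $\alpha$ such that $r_\alpha\ge r_\beta$. Since $F_\beta\subseteq F_\alpha$, row operations replace $\xi_\beta$ by $(0,x_\beta-\sum_\alpha y_{\beta\alpha}x_\alpha)$. The matrix of $d\sigma$ is now block triangular. In the coordinates $\Omega_{ar}=\langle e_a,\dot e_r\rangle$ on the flag manifold, the pivot rows contribute the factor $\prod_r(\det H_r^{\rm piv})^{1/2}$.

The other rows are those of $X$, except that the Gaussian vectors have the covariance $I+yy^T$. Write this matrix as $LL^T$ with $L$ lower triangular. As $r_\beta$ decreases with $\beta$, further row operations make the vectors independent and produce the factor
$$
\prod_\beta L_{\beta\beta}^{\,r_\beta}=\prod_{r=1}^k\det\big((I+yy^T)_{r_\beta,r_{\beta'}\ge r}\big)^{1/2}=\prod_{r=1}^k\Big(\frac{\det H_r}{\det H_r^{\rm piv}}\Big)^{1/2}.
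$$
By \eqref{eq:metric}, orthonormal coordinates are $(\la_r-\la_a)^{1/2}\Omega_{ar}$. Altogether the index $i$ multiplies $\E|\det X|$ by
$$
\E\prod_r(\det H_r)^{1/2}\cdot\prod_{\la_r>\la_a}(\la_r-\la_a)^{-1/2}.
$$
By the law of large numbers, $H_r/N$ tends to $\mathrm{diag}(\la_r-\la_a)_a$, and all its moments are bounded. So the product of these factors over $i$ is $(1+o(1))N^{D/2}$.
\end{proof}

\section{Random determinants}

We keep the setting of \S\ref{se:avdet} and let the weights range over a compact subset of $(0,\infty)^B$. This section is devoted to the following two results.

\begin{thm}\label{thm:det}
Let $z$ be balanced. Assume that $F_*$ is invariant under $\cC$ and that $\bigoplus_bF_b^{\,n_b}\simeq(\R^k)^M$ as $\cC$-modules. Then
$$
\cA(z)=(1+o(1))\ \frac{2^{a_+/2}}{|O(k)z|}\Big(\frac{2\pi}N\Big)^{a_-/2},
$$
uniformly in $F_*$ and on compact sets of balanced configurations with constant $\dim\cC$.
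\end{thm}

The assumption holds in the standard case, because $\sum_bn_b\tr(P_bY)=M\tr Y$.

\begin{thm}\label{thm:bound}
For all balanced $z$ and all $F_*$ we have $\cA(z)\le C\det(I+N\Delta_-)^{-1/2}$.
\end{thm}

\subsection{An integral of bounded dimension}

For $\e\in\{0,1\}$ put
$$
I_\e:=\E\det(X^TX+\e/N)^{1/2}.
$$
Then $\gamma_{k,M}\cA=I_0\le I_1$. Let $d\mu(S)=(\det S)^{-(k+1)/2}dS$ be the invariant Riemannian volume on the positive definite matrices. For $S=g^Tg$ we put $\Sigma_b:=(I+NgP_bg^T)^{-1}$. Completing the square gives
\begin{equation}\label{eq:var}
\langle y,\Sigma_by\rangle=\min_{v\in F_b}\big(|y-gv|^2+|v|^2/N\big).
\end{equation}
We denote by $\Pf_b$ the Pfaffian of the compression to $F_b\otimes\C^2$.

\begin{prop}\label{pro:rep}
There is a number $c_N$, depending only on $k,M,N$, such that
$$
I_\e=c_N\int\!\!\int_\cQ\Psi_\e(S)\,\Phi_\e(S,Q)\,dQ\,d\mu(S),
$$
where, with a $k\times2k$ matrix $\theta$ of generators,
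\begin{align*}
\Psi_\e(S)&:=e^{-\e\tr S/2}(\det S)^{M/2}\prod_b\det(S_b+1/N)^{-n_b/2},\\
\Phi_\e(S,Q)&:=e^{\e\tau(Q)}\Pf(Q)^{k-M}\int d\theta\ e^{\e\tau(\theta^T\theta)/N}\prod_b\Pf_b\Big(Q+\frac{\e J+\theta^T\Sigma_b\theta}N\Big)^{n_b}.
\end{align*}
\end{prop}

\begin{proof}
A Gaussian integral over $T\in\R^{M\times k}$ gives
$$
I_\e=(2\pi)^{-kM/2}\int e^{-\e\|T\|^2/2N}\,\E\Big(\det(X^TX+\e/N)\,e^{-|XT|^2/2}\Big)\,dT .
$$
The integrand depends only on $S:=T^TT/N$, and $dT$ is mapped to a multiple of $(\det S)^{M/2}d\mu(S)$. We may take for $T$ the matrix $\sqrt N g$ followed by zero rows. The weight $e^{-|XT|^2/2}$ then has the expectation $\prod_b\det(I+NS_b)^{-n_b/2}$. After normalization, it leaves the $x_{b,j}$ independent and Gaussian, and changes their covariance to $\Sigma_b\oplus I$.

Now write $\det(X^TX+\e/N)$ as the Berezin integral of
$$
\exp\big(\langle X\vartheta^1,X\vartheta^2\rangle+\e\tau(\vartheta^T\vartheta)/N\big)
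$$
over an $M\times2k$ matrix $\vartheta$. Split $\vartheta$ into its first $k$ rows $\theta$ and the remaining rows $\theta'$. By Wick's formula, the expectation of the factor that belongs to $x_{b,j}$ is
$$
\Pf_b\big(J+\theta^T\Sigma_b\theta+\theta'^T\theta'\big).
$$
Indeed, both expressions are the sum, over all subsets $A$ of an orthonormal basis of $F_b$, of the Pfaffians of $\theta^T\Sigma_b\theta+\theta'^T\theta'$ on $A\times\{1,2\}$. If $\e=0$, only the top term of each factor contributes to the integral, so $J$ may be replaced by $\e J$. It remains to apply Lemma~\ref{le:boson} to $\theta'$. The powers of $N$ that arise depend only on $k$ and $M$.
\end{proof}

We extend $\Delta$ to $2k\times2k$ matrices by the same formula, and we define a quadratic form on $\R^{k\times k}$ by
$$
q(Y):=\sum_b\frac{n_b}N\|\Sigma_b^{1/2}YP_b\|^2 .
$$

\begin{lemma}\label{le:Phi}
We have $|\Phi_\e(S,Q)|\le Ce^{-cN\Delta(Q)}\det(q+\e/N)$.
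\end{lemma}

\begin{proof}
Let $b\in B$ and $E:=P_b^\perp QP_b$. As $Q$ is unitary, we have $|\Pf_bQ|^4=\det(I-E^*E)\le e^{-\|E\|^2}$. Hence $p_b:=\Pf_b(Q+\e J/N)$ satisfies $|p_b|\le(1+C/N)e^{-\|E\|^2/4}$. The $b$th factor in $\Phi_\e$ equals
$$
\Big(p_b+\frac{\omega_b}N\Big)^{n_b}=\sum_{j\le k^2}\binom{n_b}jN^{-j}p_b^{\,n_b-j}\omega_b^j ,
$$
where $\omega_b$ is an even polynomial in the entries of $\Sigma_b^{1/2}\theta^\alpha P_b$, $\alpha=1,2$, with bounded coefficients and without constant term.

Let $L$ be the linear map that sends $Y$ to the list of all matrices $(n_b/N)^{1/2}\Sigma_b^{1/2}YP_b$, including $b=*$, together with $(\e/N)^{1/2}Y$. Then $L^TL=q+\e/N$. The integrand of $\Phi_\e$ is a polynomial in the boundedly many entries of $L\theta^1$ and $L\theta^2$, and its coefficients are $O(e^{-cN\Delta(Q)})$. The Berezin integral of a monomial is either zero or, up to sign, a product of two maximal minors of $L$. By the Cauchy--Binet formula, such a product is at most $\det L^TL$ in absolute value.
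\end{proof}

\subsection{Laplace method at a balanced configuration}

The integrand of $I_0$ concentrates along two submanifolds attached to the commutant. One is the cone $\cC_{>0}$ of positive definite elements of $\cC$, with its induced Riemannian volume $d\mu_\cC$. The other is
$$
\cQ_\cC:=\{Q\in\cQ\mid\Delta(Q)=0\}=e^{i\cJ_\cC}J,\qquad\text{where }\cJ_\cC:=\cJ\cap(\cC\otimes\HH).
$$
For $Y\in\cC$, let $\det(Y|\cC)$ be the determinant of the left multiplication by $Y$ on $\cC$. The following identity is verified in \S\ref{app:gamma}.

\begin{lemma}\label{le:gamma}
We have
$$
|\cQ_\cC|\int_{\cC_{>0}}e^{-\tr Y/2}\det(Y|\cC)\,d\mu_\cC(Y)=(2\pi)^{\dim\cC}\,|O(\cC)| .
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We evaluate $I_0$ with Proposition~\ref{pro:rep}. All estimates have the stated uniformity, since the positive eigenvalues of $\Delta$ stay away from zero.

\smallskip
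\emph{1. Coordinates.} By Mostow's decomposition \cite{Mo}, we can write uniquely $S=S_0^{1/2}e^HS_0^{1/2}$ with $S_0\in\cC_{>0}$ and a symmetric $H\perp\cC$. Then $d\mu(S)=j(H)\,dH\,d\mu_\cC(S_0)$, where $j(0)=1$ and $j(H)\le e^{C\|H\|}$. We choose $g=e^{H/2}S_0^{1/2}$.

If $u\in\cC\otimes\C^{2\times2}$ is unitary, the assumption on the modules gives
$$
\prod_b\det(u|F_b\otimes\C^2)^{n_b}=(\det u)^M .
$$
Substituting $\theta u^T$ for $\theta$, we see that $\Phi_0(S,uQu^T)=\Phi_0(S,Q)$. These $u$ act transitively on $\cQ_\cC$. Near $\cQ_\cC$ it is thus enough to consider $Q=e^{iK}J$ with $K\in\cJ$ orthogonal to $\cJ_\cC$. On this space $\Delta$ is positive definite, and it is the sum of the nonzero part of $\Delta_+$ and three copies of the nonzero part of $\Delta_-$. It follows that $\Delta(Q)\ge c\,\mathrm{dist}(Q,\cQ_\cC)^2$ on $\cQ$.

\smallskip
\emph{2. Domination.} By the assumption on the modules, $(\det S)^M\prod_b(\det S_b)^{-n_b}$ does not depend on $S_0$. Therefore
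\begin{equation}\label{eq:Psi0}
\Psi_0(S)=e^{-N\phi_z(e^H)/2+O(\|H\|)}\prod_b\det(I+S_b^{-1}/N)^{-n_b/2}.
\end{equation}
Since $S\le e^{\|H\|}S_0$, the product is at most $\det(I+e^{-\|H\|}S_0^{-1}/N)^{-M/2}$. For every fixed $p$, this is $O\big(e^{p\|H\|}(1+\|S_0^{-1}\|)^{-p}\big)$.

Decompose $Y=Y_0+Y_1$ with $Y_0\in\cC$ and $Y_1\perp\cC$. Both summands of $\R^{k\times k}$ are invariant under left multiplication by $S_0$. Taking $y=e^{H/2}Ye$ and $v=S_0^{-1/2}P_bYe$ in \eqref{eq:var}, for $e\in F_b$, we get
$$
q(e^{H/2}Y)\le C\big(e^{\|H\|}\|Y_1\|^2+\|S_0^{-1/2}Y\|^2/N\big).
$$
This bounds $\det q$. With Lemma~\ref{le:bal}(3) and Lemma~\ref{le:Phi} we obtain, for every fixed $p$,
$$
N^{\dim\cC}j(H)\,|\Psi_0\Phi_0|\le Ce^{-cN[H]-cN\Delta(Q)}\,(1+\|S_0^{-1}\|)^{-p}\det(S_0|\cC)^{-1}.
$$
For large $p$ the factor involving $S_0$ is integrable, because the integral in Lemma~\ref{le:gamma} converges and its integrand without the exponential is homogeneous. So we may put $H=\hat H/\sqrt N$ and $K=\hat K/\sqrt N$ and pass to the limit under the integral.

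\smallskip
\emph{3. The limit.} By \eqref{eq:taylor} and \eqref{eq:Psi0},
$$
\Psi_0\to\exp\Big(-\frac14\Delta(\hat H)-\frac m2\tr S_0^{-1}\Big),\qquad \Pf(Q)^{k-M}\prod_b\Pf_b(Q)^{n_b}\to\exp\Big(-\frac14\Delta(\hat K)\Big).
$$
In the Berezin integral we substitute $\theta^\alpha=e^{H/2}(\sqrt N\theta_0^\alpha+\theta_1^\alpha)$, where $\theta_0^\alpha$ takes values in $\cC$ and $\theta_1^\alpha$ in $\cC^\perp$. As $\tr H=0$, this produces the factor $N^{-\dim\cC}$.

For $Y_0\in\cC$ and $e\in F_b$ we have $e^{H/2}Y_0e=gv$ with $v=S_0^{-1/2}Y_0e\in F_b$. Moreover $\Sigma_bgv=g(I+NS_b)^{-1}v$. Hence $\Sigma_bgv=O(1/N)$ and $N\langle gv',\Sigma_bgv\rangle\to\langle v',v\rangle$ for $v'\in F_b$, while $\Sigma_b\to P_b^\perp$. It follows that the compression of $\theta^T\Sigma_b\theta$ to $F_b\otimes\C^2$ tends to that of
$$
\theta_0^TS_0^{-1}\theta_0+\theta_1^TP_b^\perp\theta_1 .
$$
After division by $\Pf_b(Q)^{n_b}$, the factor with $b=*$ tends to one, and the product of the other factors tends to
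$$
\exp\big(m\langle\theta_0^1,S_0^{-1}\theta_0^2\rangle+\langle\theta_1^1,\Delta\theta_1^2\rangle\big).
$$
Its Berezin integral is $\det(mS_0^{-1}|\cC)\,\detp\Delta_+\,\detp\Delta_-$.

\smallskip
\emph{4. Evaluation.} The integrals over $H$ and $K$ contribute
$$
\Big(\frac{4\pi}N\Big)^{a_+/2}(\detp\Delta_+)^{-1/2}\quad\text{and}\quad\Big(\frac{2\pi}N\Big)^{(a_++3a_-)/2}(\detp\Delta_+)^{-1/2}(\detp\Delta_-)^{-3/2}.
$$
The remaining integral is that of Lemma~\ref{le:gamma}, with $Y=mS_0^{-1}$. Since $\dim\cC+a_++a_-=k^2$, we arrive at
$$
I_0=(1+o(1))\,c_N\Big(\frac{2\pi}N\Big)^{k^2+a_-/2}\,2^{a_+/2}\,|O(\cC)|\,(\detp\Delta_-)^{-1/2}.
$$
For the trivial configuration, this says that
\begin{equation}\label{eq:cN}
\gamma_{k,M}=(1+o(1))\,c_N\,(2\pi/N)^{k^2}\,|O(k)| .
\end{equation}
We divide the two formulas and use \eqref{eq:orbit}.
\end{proof}

\subsection{A uniform upper bound}

The advantage of $I_1$ over $I_0$ is that its integrand decays rapidly in all directions of $S$, whatever the commutant is.

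\begin{proof}[Proof of Theorem~\ref{thm:bound}]
Put $\kappa:=1+\|S\|+\|S^{-1}\|$. Up to a factor $O(\kappa^C)$, the function $\Psi_1(S)$ is bounded by
$$
e^{-\tr S/2}\det(I+S^{-1}/N)^{-Nm/2}\,e^{-N\phi_z(S+1/N)/2}.
$$
By Lemma~\ref{le:bal}(2), this is $O\big(\kappa^{-p}e^{-N\Delta(S)/4\kappa^2}\big)$ for every fixed $p$. Taking $y=gYe$ and $v=P_bYe$ in \eqref{eq:var}, and using $\Sigma_*\le I$, we get
$$
q(gY)+\|gY\|^2/N\le C\kappa\big(\Delta(Y)+\|Y\|^2/N\big).
$$
Therefore $\det(q+1/N)\le C\kappa^CN^{-k^2}\det(I+N\Delta)$. Integrating over the dyadic ranges of $\kappa$, we find
\begin{equation}\label{eq:Sint}
\int\Psi_1\det(q+1/N)\,d\mu\le CN^{-k^2}\det(I+N\Delta)\,\det(I+N\Delta_+)^{-1/2}.
\end{equation}

Next we claim that
\begin{equation}\label{eq:Qint}
\int_\cQ e^{-cN\Delta(Q)}dQ\le C\det(I+N\Delta_+)^{-1/2}\det(I+N\Delta_-)^{-3/2}.
\end{equation}
Put $U:=QJ^{-1}$, so that $\Delta(Q)=\Delta(U)=\frac12\sum_bw_b\|[P_b,U]\|^2$. The integrand is invariant under $U\mapsto e^{it}U$. For at least half of all $t$, the spectrum of $e^{it}U$ has angular distance at least $\pi/4k$ from $-1$. At the cost of a factor $2$ we may thus restrict to such $U$. On this set, the Cayley transform $K=i(I-U)(I+U)^{-1}\in\cJ$ is a bounded coordinate in which $dQ$ has bounded density. The identity
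$$
[P_b,K]=-2i(I+U)^{-1}[P_b,U](I+U)^{-1}
$$
shows that $\Delta(K)\le C\Delta(U)$, and \eqref{eq:Qint} follows.

Lemma~\ref{le:Phi}, \eqref{eq:Sint} and \eqref{eq:Qint} give $I_1\le Cc_NN^{-k^2}\det(I+N\Delta_-)^{-1/2}$. We conclude with \eqref{eq:cN}.
\end{proof}

\section{Asymptotics}

\subsection{The expected number of real solutions}

\begin{thm}\label{thm:mean}
In the situations \textup{(I)} and \textup{(II)}, every continuous $O(k)$-invariant function $\psi$ on $\cO$ satisfies
$$
\lim_{N\to\infty}\Big(\frac{2\pi}N\Big)^{d/2}\E Z(\psi)=\int_{\cM(\la)}\psi .
$$
\end{thm}

\begin{proof}
By Proposition~\ref{pro:KR} and \eqref{eq:reduce},
$$
\E Z(\psi)=(1+o(1))\Big(\frac N{2\pi}\Big)^{D/2}\int_\cO\psi(F)\,e^{-Nf(F)/2}\cA(F^*)\,dF .
$$
We have $\cA(F^*)\le C$ by Theorem~\ref{thm:bound}. So for each $\eta>0$ the region $f\ge\eta^2$ contributes an exponentially small amount. Outside this region we have $|F-F^*|<\eta$.

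Suppose first that $\psi$ vanishes near $\cZ\setminus\cZ^\circ$. For small $\eta$, the relevant $F^*$ lie in a compact subset of $\cZ^\circ$, where Theorem~\ref{thm:det} applies. We use Laplace's method in the directions normal to $\cZ^\circ$. By Proposition~\ref{pro:horn}(3), the leading term is
$$
\int_{\cZ^\circ}\psi(z)\Big(\frac N{2\pi}\Big)^{D/2}\Big(\frac\pi N\Big)^{a_+/2}\Big(\frac{2\pi}N\Big)^{\dim W'/2}\frac{2^{a_+/2}}{|O(k)z|}\Big(\frac{2\pi}N\Big)^{a_-/2}dz .
$$
By \eqref{eq:dim} and the coarea formula, this equals $(N/2\pi)^{d/2}\int_{\cM(\la)}\psi$. In particular the situation (II) is settled.

In the situation (I) it remains to bound $\E Z(\chi_\eta)$, where $\chi_\eta$ is the indicator function of the $\eta$-neighborhood of $\cZ\setminus\cZ^\circ$. Let $\cS_\eta$ be the part of $\cS$ within distance $2\eta$ of $\cZ\setminus\cZ^\circ$. Its $d$-dimensional volume $|\cS_\eta|$ tends to zero with $\eta$, by Proposition~\ref{pro:horn}(2). By the entropy bound for bounded semialgebraic sets \cite[Ch.~3 and~5]{YC}, we can cover $\cS_\eta$ by at most $(C|\cS_\eta|+o(1))N^{d/2}$ balls of radius $N^{-1/2}$, where $C$ does not depend on $\eta$. We call their centers $z_j\in\cS_\eta$.

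For skew-symmetric $\Omega$ we have $|e^\Omega z-z|^2\le\Delta(\Omega)$. Integrating over the ellipsoid $\|\Omega\|^2+N\Delta(\Omega)\le1$, we deduce from Theorem~\ref{thm:bound} that
$$
\cA(z)\le C\int_{O(k)}e^{-N|oz-z|^2}do .
$$
If $\chi_\eta(F)=1$ and $f(F)<\eta^2$, then the orbit of $F^*$ comes within $N^{-1/2}$ of some $z_j$. Since $f(F)\ge|F-F^*|^2$, the triangle inequality gives
$$
e^{-Nf(F)/2}\cA(F^*)\le C\int_{O(k)}e^{-N|F-oF^*|^2/4}do\le C\sum_j\int_{O(k)}e^{-N|F-oz_j|^2/8}do .
$$
The integral of each summand over $F\in\cO$ is $O(N^{-D/2})$. Hence
$$
\limsup_{N\to\infty}N^{-d/2}\,\E Z(\chi_\eta)\le C|\cS_\eta| ,
$$
which completes the proof.
\end{proof}

\subsection{The typical number of real solutions}\label{se:lln}

\begin{thm}\label{thm:lln}
Assume \textup{(I)} with $\la$ stable, or \textup{(II)}. Then $(2\pi/N)^{d/2}Z(\psi)$ converges in $L^1$ to $\int_{\cM(\la)}\psi$, for every continuous $O(k)$-invariant function $\psi$.
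\end{thm}

\begin{proof}
If $d=0$, there is at most one solution and $\cM(\la)$ is a point, so Theorem~\ref{thm:mean} suffices. Let $d\ge1$. By Theorem~\ref{thm:mean} we may assume that $\psi$ is nonnegative and vanishes near $\cZ\setminus\cZ^\circ$. Let $u$ be the product of $\psi$ with the indicator function of $\{f\le L/N\}$. The Laplace computation above shows that $\limsup_N N^{-d/2}\,\E Z(\psi-u)$ tends to zero as $L\to\infty$. It is therefore enough to prove that, for fixed $L$, the variance of $Z(u)$ is $o(N^d)$.

By Proposition~\ref{pro:horn}(4), we have $a_+=\binom{k+1}2-1$, $a_-=\binom k2$ and $d=D-a_+-a_-$. Every $F$ in the support of $u$ has the form $gz$, where $g=I+O(N^{-1/2})$ and $z$ lies in a compact subset of $\cZ^\circ$. The support has volume $O(N^{-a_+/2})$, and $\rho_1\asymp N^{(D-a_-)/2}$ on it. In what follows, $F=gz$ and $F'=g'z'$ are two such points.

\smallskip
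\emph{1. Two solutions meet only in the origin.} For a subspace $U\subseteq\R^k$ of dimension $0<p<k$ with projection $P_U$, a look at the principal angles shows that
$$
\tr(P_bP_U)-\dim(F_b\cap U)\ge\|P_b^\perp P_UP_b\|^2 .
$$
For the configuration $z$ this gives $\sum_bw_b\dim(F_b\cap U)\le mp-\Delta(P_U)\le mp-c$. The same bound then holds for $gz$.

Suppose that $\dim(V\cap V')=p$. The vanishing of $\sigma$ at both $(V,F)$ and $(V',F')$ then imposes at least $(2k-p)M+cN$ independent linear conditions on the $\xi_\beta$. Such pairs form a set of dimension at most $(2k-p)M+O(1)$. So almost surely they do not occur.

\smallskip
\emph{2. The density of pairs.} We represent $V,V'$ by orthonormal frames and put
$$
W:=V\oplus V',\qquad R:=V^TV',\qquad\Lambda:=I-RR^T,\qquad S:=\begin{pmatrix}I&R\\R^T&I\end{pmatrix}.
$$
For independent uniform frames, $R$ has the density $(1+o(1))(M/2\pi)^{k^2/2}(\det\Lambda)^{(M-k-1)/2}$ on $\{\|R\|_\op<1\}$. The components of $\sigma$ at the two points that belong to a vector of type $b$ have the covariance $S_b$, the compression of $S$ to $F_b\oplus F'_b$.

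Condition on the vanishing of $\sigma$ at both points. Then $\xi_\beta=\zeta_\beta+x_\beta$, where $x_\beta$ is standard Gaussian in $W^\perp$ and $\zeta_\beta$ is an independent standard Gaussian in the orthogonal complement of $VF_\beta+V'F'_\beta$ in $W$. The derivative of $\sigma$ at $(V,F)$ has two groups of columns. Those from $\mathrm{Hom}(V,W^\perp)$ depend only on the $x_\beta$. The remaining $k^2+D$ columns form a matrix $Y$ that is linear in the $\zeta_\beta$. We define $Y'$ likewise and put $\vol Y:=\det(Y^TY)^{1/2}$.

Given the $\zeta_\beta$, we apply an orthogonal matrix to the list of vectors of each type $b$, so that $\zeta_\beta=0$ for $n_b:=Nw_b-2k$ of them. This changes neither the absolute determinants nor the distribution of the $x_\beta$. The image of $Y$ now lies in the sum of the $F_\beta$ over the boundedly many other $\beta$. Let $\mathcal E$ be its orthogonal complement in this sum, and define $\mathcal E'$ in the same way. The expectation over the $x_\beta$ of the product of the two absolute Jacobians is then
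$$
\gamma_{2k,M-k}\,\vol Y\,\vol Y'\,\cA(F\oplus F'),
$$
where $F\oplus F'$ is a configuration in $\R^{2k}$ with the additional subspace $F_*=\mathcal E\oplus\mathcal E'$. From \eqref{eq:gamma} we get
$$
\gamma_{2k,M-k}\,\gamma_{k,M}^{-2}=(1+o(1))\,(2\pi)^{-k^2}(2\pi/M)^{k^2/2}\,|G(k,2k)| .
$$
By the Kac--Rice formula \cite[Thm.~6.3]{AW}, the pairs of solutions with $V\cap V'=0$ thus have the following density on $\cO\times\cO$:
\begin{equation}\label{eq:rho2}
\rho_2(F,F')=(1+o(1))\,\frac{|G(k,2k)|}{(2\pi)^{D+k^2}}\int\omega(R)\,\E\big(\vol Y\vol Y'\,\cA(F\oplus F')\big)\,dR,
\end{equation}
where $\omega(R):=(\det\Lambda)^{(M-k-1)/2}\prod_{b\in B}(\det S_b)^{-n_b^+/2}$.

\smallskip
\emph{3. Two estimates.} Put $\Delta_{F,F'}(R):=\sum_bw_b\|P_bRP_b'^\perp\|^2$, and abbreviate $\Delta':=\Delta_{z,z'}$ and $\Theta:=\det(I+N\Delta')$. The forms $\Delta_\pm$ of $z\oplus z'$ are $\Delta_\pm(z)\oplus\Delta_\pm(z')\oplus\Delta'$. The kernel of $\Delta'$ consists of the intertwiners of $z$ and $z'$, so it has dimension at most one by Schur's lemma. Hence \eqref{eq:equiv}, Theorem~\ref{thm:bound} and compactness give
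\begin{equation}\label{eq:A2}
\cA(F\oplus F')\le CN^{-a_-}\Theta^{-1/2},\qquad\Theta\ge cN^{k^2-1}.
\end{equation}

Next, write $\Lambda=t^2e^H$ with $\tr H=0$. We have
$$
\det S_b=\det\big(\Lambda_b+P_bRP_b'^\perp R^TP_b\big)\ge\det\Lambda_b\cdot\big(1+\|P_bRP_b'^\perp\|^2/\|\Lambda\|_\op\big).
$$
Moreover $\phi_F(\Lambda)\ge c[H]-C/N$, by \eqref{eq:cocycle} and Lemma~\ref{le:bal}(3). Since $\sum_b(n_b^+-Nw_b)r_b=D$, it follows that
\begin{equation}\label{eq:omega}
\omega(R)\le C(\det\Lambda)^{-\frac{k+1}2}\,t^{-D}\,e^{-cN[H]}\Big(1+\frac{c\,\Delta_{F,F'}(R)}{\|\Lambda\|_\op}\Big)^{-cN}.
\end{equation}
Here and below, factors $e^{C\|H\|}$ are absorbed into $e^{-cN[H]}$. We split $\rho_2=\rho_2^{\rm far}+\rho_2^{\rm near}$ according to whether $\|\Lambda\|_\op\ge\frac12$ or not.

\smallskip
\emph{4. Distant planes.} Put $h_\beta:=V^T\zeta_\beta$ and $h'_\beta:=V'^T\zeta_\beta$. Their covariances are at most $P_\beta^\perp$ and $P_\beta'^\perp$. We parametrize $\mathrm{Hom}(V,W\cap V^\perp)$ by $A\mapsto(V'-VR)A$. After adding to the column of $A$ the column of the tangent vector $RA\cdot F$, we find that $\vol Y=(\det\Lambda)^{-k/2}\vol\tilde Y$, where
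\begin{equation}\label{eq:Ytilde}
\tilde Y(A,\dot F)=\big(F_\beta\ni e\mapsto\langle h'_\beta,Ae\rangle+\langle h_\beta,\dot F_\beta e\rangle\big)_\beta .
\end{equation}
We have $\E|\tilde Y(A,\dot F)|^2\le C\big(N\Delta'(A^T)+\|A\|^2+N|\dot F|^2\big)$. Apply Hadamard's inequality in an eigenbasis of the right-hand side, and use that all moments of the norm of a Gaussian vector are comparable. This gives $\E(\vol\tilde Y)^2\le CN^D\Theta$, and the same holds for $Y'$.

If $\|\Lambda\|_\op\ge\frac12$, then $t^{-2}\le2e^{\|H\|}$. By \eqref{eq:A2} and \eqref{eq:omega}, the integrand in \eqref{eq:rho2} is then at most
\begin{equation}\label{eq:dom}
CN^{D-a_-}\,\Theta^{1/2}\,e^{-cN\Delta'(R)} .
\end{equation}
Integrating over $R$, we obtain $\rho_2^{\rm far}\le CN^{D-a_-}\le C\rho_1(F)\rho_1(F')$.

Suppose in addition that the orbits of $F$ and $F'$ have distance at least $\eta>0$. Then $\Delta'$ is uniformly positive definite, and by \eqref{eq:dom} we may put $R=\hat R/\sqrt N$ and pass to the limit. We have $\omega(R)\to e^{-\Delta'(\hat R)/2}$. By \eqref{eq:Ytilde} and the law of large numbers,
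$$
\E(\vol Y\vol Y')=(1+o(1))\,N^{k^2+D}\det\Delta' .
$$
The commutant of $z\oplus z'$ is $\R\oplus\R$, and the assumptions of Theorem~\ref{thm:det} hold because both Jacobians are square. Together with \eqref{eq:orbit}, \eqref{eq:equiv} and $|O(2k)|=2^{k^2/2}|G(k,2k)|\,|O(k)|^2$, this theorem gives
$$
\cA(F\oplus F')=(1+o(1))\,\frac{\cA(F)\cA(F')}{|G(k,2k)|}\Big(\frac{2\pi}N\Big)^{k^2/2}(\det\Delta')^{-1/2}.
$$
The integral of $\omega$ contributes another factor $(2\pi/N)^{k^2/2}(\det\Delta')^{-1/2}$. So $\det\Delta'$ cancels in \eqref{eq:rho2}, and $\rho_2^{\rm far}=(1+o(1))\rho_1(F)\rho_1(F')$, uniformly for these pairs.

As $d\ge1$, the diagonal of $\cM(\la)\times\cM(\la)$ has measure zero. Using Theorem~\ref{thm:mean} and letting $\eta\to0$, we conclude that
$$
\iint u(F)u(F')\,\rho_2^{\rm far}\,dF\,dF'=(\E Z(u))^2+o(N^d).
$$

\smallskip
\emph{5. Nearby planes.} Now let $\|\Lambda\|_\op<\frac12$. Then $A:=R^T$ and $A^{-1}$ are bounded, and $\|V'A-V\|_\op=\|\Lambda\|_\op^{1/2}$. Put $\delta:=|F'-AF|$, so that $\Delta_{F,F'}(R)\ge c\delta^2$.

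For each $i$, choose a matrix $\Omega_i=O(\delta)$ such that $A(I+\Omega_i)$ maps the $i$th flag of $F$ to that of $F'$. Let $\dot F$ be the tangent vector defined by the $\Omega_i$. For $e\in F_\beta$ we have $\langle h'_\beta,A(I+\Omega_i)e\rangle=0$, and therefore
$$
\langle h'_\beta,Ae\rangle+\langle h_\beta,\Omega_ie\rangle=\langle\zeta_\beta,(V-V'A)\Omega_ie\rangle=O\big(\delta\,\|\Lambda\|_\op^{1/2}\,|\zeta_\beta|\,|e|\big).
$$
By \eqref{eq:Ytilde}, these are the components of the image under $Y$ of a vector of length at least $\|(V'-VR)A\|\ge c\|\Lambda\|_\op^{1/2}$. Hence
$$
\vol Y\le C\delta\Big(\sum_\beta|\zeta_\beta|^2\Big)^{(k^2+D)/2}.
$$
The same argument, with $A^{-1}$ in place of $A$, applies to $Y'$. Thus $\E(\vol Y\vol Y')\le C\delta^2N^{k^2+D}$.

We insert this bound, \eqref{eq:A2} and \eqref{eq:omega} into \eqref{eq:rho2}, and integrate over $F'$ first:
$$
\int_\cO\delta^2\big(1+c\delta^2/\|\Lambda\|_\op\big)^{-cN}dF'\le C\big(t^2e^{\|H\|}/N\big)^{D/2+1}.
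$$
In the coordinates $R=(I-\Lambda)^{1/2}o$ with $o\in O(k)$, we have
$$
(\det\Lambda)^{-\frac{k+1}2}dR\le Ce^{C\|H\|}\,do\,dH\,\frac{dt}t .
$$
The integral over $t$ is at most $\int_0^1t\,dt$, and the one over $H$ is $O(N^{-a_+/2})$. Collecting the powers of $N$, we get
$$
\int u(F')\,\rho_2^{\rm near}\,dF'\le CN^{k^2+D}\,N^{-a_--\frac{k^2-1}2}\,N^{-\frac D2-1}\,N^{-\frac{a_+}2}=CN^{\frac{D-a_-}2}.
$$
So the nearby pairs contribute $O(N^{d/2})$ to $\E Z(u)^2$. The same holds for the pairs with $V=V'$. Together with Step~4, this shows that the variance is $o(N^d)$.
\end{proof}

\begin{cor}\label{cor:almost}
Fix $k\ge2$, $s\ge3$ and $\eta>0$. Consider the Schubert problems $\la$ on $G(k,k+N)$ with $s$ conditions and $c(\la)>0$. For all but a fraction $o(1)$ of them, as $N\to\infty$, the number of real solutions is within a factor $1\pm\eta$ of $(2\pi)^{-d/2}|\cM(\la)|$ with probability at least $1-\eta$.
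\end{cor}

\begin{proof}
By \cite{KT,KTW}, these problems are the lattice points in the $N$th dilate of a rational polytope of dimension $sk-1$, namely the set of shapes with $m=1$ and $\cZ\ne\emptyset$. The shapes in this polytope that are not regular lie on finitely many hyperplanes. So all but an arbitrarily small fraction of the shapes $\la/N$ lie in a fixed compact set of regular shapes. On this set the volume of the Horn space is continuous and positive, and the convergence in Theorem~\ref{thm:lln} is uniform, since it holds along every convergent sequence. Finally, $|\cM(\la)|=N^{d/2}|\cM(\la/N)|$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{le:KN}}\label{app:KN}

Choose symmetric $H_j$ with $\phi_F(e^{H_j})\to-f(F)$. We may replace $H_j$ by a minimizer on the segment $[0,H_j]$. Then $t\mapsto\phi_F(e^{tH_j})$ has a nonpositive derivative at $t=1$. Put $g_j:=e^{H_j/2}$, and let $P_{j,b}$ be the projections of $g_jF$. By \eqref{eq:cocycle} and \eqref{eq:taylor}, the condition on the derivative reads
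\begin{equation}\label{eq:slope}
\sum_bw_b\tr(P_{j,b}H_j)\le m\tr H_j .
\end{equation}
Let $v$ be a unit Pl\"ucker vector of $g_jF_b$, and let $\alpha_i$ be the principal angles between $g_jF_b$ and $F_b$. Jensen's inequality gives
$$
|g_j^{-1}v|\prod_i\cos\alpha_i=\langle v,g_j^{-1}v\rangle\ge e^{-\tr(P_{j,b}H_j)/2}.
$$
Moreover $-\sum_i\log\cos^2\alpha_i\ge\sum_i\sin^2\alpha_i=\frac12\|P_{j,b}-P_b\|^2$. Note that $|g_j^{-1}v|^2$ is the determinant of the compression of $e^{-H_j}$ to $g_jF_b$. Summing over $b$ and using \eqref{eq:slope}, we get
$$
|g_jF-F|^2\le\phi_{g_jF}(e^{-H_j})=-\phi_F(e^{H_j})\le f(F).
$$
Let $F^*$ be the limit of a subsequence of the $g_jF$. By \eqref{eq:cocycle} we have $\phi_{g_jF}\ge-f(F)-\phi_F(e^{H_j})$, so $\phi_{F^*}\ge0$. Hence $F^*$ is balanced by \eqref{eq:taylor}. \qed

\subsection{Proof of Proposition~\ref{pro:horn}}\label{app:horn}

Consider first a point $z\in\cZ$ with $\cC=\R$. By \eqref{eq:taylor} and Lemma~\ref{le:bal}(1), the map $F\mapsto\sum_bw_bP_b-mI$ to the traceless symmetric matrices is a submersion at $z$, and the normal space of $\cZ$ is $\{H\cdot z\mid H=H^T\}$. The stabilizer of $z$ is $\{\pm I\}$. By \eqref{eq:cocycle} we have $f(e^Hz)=\phi_z(e^{2H})=2\Delta(H)+O(\|H\|^3)$. This proves all assertions in the situation (II).

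Now assume (I). Let $\cO_\C$ be the product of the complex flag manifolds, with the Hermitian line bundle $\mathcal L=\bigotimes_b(\det F_b^*)^{w_b}$. Its K\"ahler metric extends the metric of $\cO$. By the Borel--Weil theorem, $c(N\la)$ is the dimension of the space of $\mathrm{SL}_k$-invariant sections of $\mathcal L^N$. So the invariant theoretic quotient $\pi\colon\cO_\C^{\rm ss}\to\cM_\C$ has dimension $d$. Let $\cZ_\C$ be the set of balanced points of $\cO_\C$. We use the following known facts \cite{KN,Lu,SL,Sj}.

\begin{itemize}
\item Every fiber of $\pi$ meets $\cZ_\C$ in a single $U(k)$-orbit. The norm of an invariant section, restricted to the fiber, is maximal on this orbit.
\item Over a smooth, dense, Zariski open set $\cM_\C^\circ\subseteq\cM_\C$, the principal stratum, the stabilizers $G_z$ of the points $z\in\cZ_\C$ are conjugate.
\item At such a point there is an orthogonal decomposition $T_z\cO_\C=\mathfrak{gl}_k(\C)z\oplus W_\C\oplus W'_\C$, where $G_z$ acts trivially on $W_\C$ and has no nonconstant invariants on $W'_\C$. The map $\pi$ is a submersion at $z$ with kernel $\mathfrak{gl}_k(\C)z\oplus W'_\C$. Near $z$, the set $\cZ_\C$ is a manifold with tangent space $\mathfrak u(k)z\oplus W_\C$.
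\end{itemize}

Put $\cZ^\circ:=\cZ\cap\pi^{-1}(\cM_\C^\circ)$. Since $\cO$ is Zariski dense in $\cO_\C$, some $F\in\cO$ is mapped to $\cM_\C^\circ$, and then $F^*\in\cZ^\circ$. Complex conjugation is an isometry that preserves all of the above. Passing to its fixed points gives (1) and the description of the normal space in (3). If $\la$ is stable, the principal stabilizer consists of scalars, which gives (4).

Tuples of real symmetric matrices that are unitarily equivalent are orthogonally equivalent. So the fibers of the semialgebraic map $\pi|_\cZ$ are the $O(k)$-orbits. Its image consists of real points of $\cM_\C$. Any semialgebraic section $\cS$ therefore satisfies (2).

It remains to expand $f$ at $z\in\cZ^\circ$. Let $\varsigma$ be an invariant section of some $\mathcal L^j$ that does not vanish at $z$. For $g\in\mathrm{SL}_k(\R)$ we have $|\varsigma(gF)|^2=|\varsigma(F)|^2e^{-j\phi_F(g^Tg)}$. Hence, near $z$,
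$$
jf(F)=\log|\varsigma(F^*)|^2-\log|\varsigma(F)|^2 .
$$
The first term is a smooth function of $\pi(F)$. So this formula extends $f$ to a smooth nonnegative function near $z$ in $\cO_\C$, which vanishes on $\cZ_\C$.

On the fiber of $\pi$ through $z$, the function $f$ is a K\"ahler potential. Its quadratic part there is thus $|x|^2+\mathrm{Re}\,p(x,x)$, with a $G_z$-invariant symmetric complex bilinear form $p$. This form vanishes on $W'_\C$, which has no invariants. Every $y\in\mathfrak u(k)z$ lies in the kernel of the quadratic part. This means that $p(x,y)=-\langle x,y\rangle$ for all $x$, with the Hermitian product linear in $x$. A vector $H\cdot z$ with $H$ real symmetric has the form $iy$ with $y\in\mathfrak u(k)z$. So $p(iy,iy)=|y|^2$ and $p(iy,W'_\C)=0$, which proves (3). \qed

\subsection{Proof of Lemma~\ref{le:gamma}}\label{app:gamma}

Both sides are multiplicative over the simple factors of $\cC$. So we may assume that $\cC$ is the algebra of $h\times h$ matrices over $\mathbb F=\R$, $\C$ or $\HH$, and that $\tr$ is $\nu$ times the real part of the usual trace.

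Let $c_\pm$ be the dimensions of the symmetric and the skew-symmetric part of $\cC$. The volume $|\cQ_\cC|$, the integral, and $|O(\cC)|$ are homogeneous in $\nu$, of the degrees $\frac12(c_++3c_-)$, $-\frac12c_+-c_-$ and $\frac12c_-$. Hence we may take $\nu=1$.

The algebra $\cC\otimes\HH$ is isomorphic to $\HH^{h\times h}$, $\C^{2h\times2h}$ or $\R^{4h\times4h}$. Accordingly, $\cQ_\cC$ is the circular ensemble $U(2h)/Sp(h)$, $U(2h)$ or $U(4h)/O(4h)$, scaled so that the identity of $\cJ_\cC$ has squared length $h$. Its volume follows from the volumes of the classical groups. The integral is the Gamma function of a symmetric cone \cite[Thm.~VII.1.1]{FK}. The values are:
{\small
$$
\begin{array}{c|c|c|c}
\mathbb F&|\cQ_\cC|&\text{integral}&|O(\cC)|\\ \hline
&&&\\[-2mm]
\R&\dfrac{(2\pi)^{h^2}}{\prod_{j=1}^h\Gamma(2j-1)}&2^{h^2}(2\pi)^{\frac{h(h-1)}4}\prod\limits_{j=h+1}^{2h}\Gamma(\tfrac j2)&\dfrac{2^{\frac h2}(2\pi)^{\frac{h(h+1)}4}}{\prod_{j=1}^h\Gamma(\frac j2)}\\[5mm]
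\C&\dfrac{2^{-2h^2}(2\pi)^{h(2h+1)}}{\prod_{j=1}^{2h}\Gamma(j)}&2^{2h^2}(2\pi)^{\frac{h(h-1)}2}\prod\limits_{j=h+1}^{2h}\Gamma(j)&\dfrac{(2\pi)^{\frac{h(h+1)}2}}{\prod_{j=1}^h\Gamma(j)}\\[5mm]
\HH&\dfrac{2^{-2h(4h+1)}(2\pi)^{h(4h+3)}}{\prod_{j=2}^{4h+1}\Gamma(\frac j2)}&2^{4h^2}(2\pi)^{h(h-1)}\prod\limits_{j=h+1}^{2h}\Gamma(2j)&\dfrac{2^{-h}(2\pi)^{h(h+1)}}{\prod_{j=1}^h\Gamma(2j)}
\end{array}
$$
}
For $\mathbb F=\C$ the assertion is immediate. In the other two cases it follows from the identities
$$
\prod_{j=1}^{2h}\Gamma\Big(\frac j2\Big)=2^{h-h^2}\pi^{h/2}\prod_{j=1}^h\Gamma(2j-1),\qquad\prod_{j=2}^{4h+1}\Gamma\Big(\frac j2\Big)=2^{-4h^2}\pi^h\prod_{j=1}^{2h}\Gamma(2j),
$$
which come from the duplication formula. \qed

\end{document}
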